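# Graded Hecke algebras, vanishing cycles and the residual spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal G$ be a split adjoint group over a global function field. We determine the part of its residual spectrum whose cuspidal support lies on a Levi subgroup with simple factors of type A. No condition is imposed on the ramification or on the zeros of $L$-functions.

The local components lie in the microlocal packets of Adams–Barbasch–Vogan. The residual spectrum embeds in the space predicted by Arthur's multiplicity formula, including its sign character. Its image is generated by finitely many explicit algebraic cycles. The proof uses constructible sheaves on the local Vogan varieties and involves no contour shifts.

## Introduction

The geometry of graded Hecke algebras turns questions about $p$-adic groups into questions about sheaves on varieties of Langlands parameters. In the form given to it by Solleveld [Sol1], following Lusztig, it provides:

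- an Ext-algebra that governs a block completed at a cuspidal support,
- a realization of the standard modules as costalks,
- a geometric form of parabolic induction.

Our goal is to use these tools at many places simultaneously, for Langlands' problem of describing the residual spectrum. The expected answer is part of Arthur's conjectures [Art]. Even these do not say which members of a packet are residual.

The problem was solved for $GL_n$ by Mœglin and Waldspurger [MW1], and for $G_2$ by Kim and Žampera [Kim1, Žam]. For classical groups there are results for the Borel subgroup [Mœ1, Kim2], and criteria that rest on Arthur's classification [Mœ2]. For all split groups, the spherical spectrum of the trivial character of the torus is known [DHO, KO1]; see also [Heg]. Degenerate Eisenstein series on groups of type $E$ were analysed in [HS]. We treat all split adjoint groups, with cusp forms of any level on Levi subgroups of type A.

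**Main results.**

Let $F$ be a global function field and $\mathcal G$ a split adjoint $F$-group with dual group $G$. Let $\mathcal M$ be a proper Levi subgroup whose simple factors have type A. Let $\tau$ be a cuspidal automorphic representation of $\mathcal M$, not necessarily unitary. It has a parameter $\phi=\phi_0|\cdot|^{-\sigma}$, with $\phi_0$ pure of weight $0$ and $\sigma$ real.

Fix a nonempty finite set of places $S$, outside which $\tau$ and a chosen additive character are unramified. Let $\mathcal A_\tau$ be the space of automorphic forms with cuspidal support $(\mathcal M,\tau)$ that are spherical outside $S$. Let $\mathcal A^2_\tau$ be its square-integrable part. Since $S$ can be enlarged, these spaces account for the entire contribution of $\mathcal M$ to the residual spectrum.

In Sections 1 and 2 we construct a product $\mathbb H$ of local Ext-algebras, and an equivalence $\mathcal F$ from its completed module category to a category of $\mathcal G(F_S)$-representations. We also construct a semialgebraic set $\mathcal X$ over
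$$V=\{x\in\mathfrak g^{\phi_0}:[\sigma,x]=x\},$$
such that $\mathbb H$ acts on its equivariant homology. Each parabolic subgroup $P$ with Levi factor $M$ gives a smooth variety $\mathcal Z_P$ that maps properly to $\mathcal X$. Their classes generate an $\mathbb H$-module $\mathbf E$. The following is a global counterpart of [Sol1, Theorem A].

**Theorem A** (see Lemma 3.1 and Theorem 3.2). *The space $\mathcal A_{\tau^\vee}$ is the continuous smooth dual of $\mathcal F(\hat{\mathbf E}/\mathrm{torsion})$.*

We call $\phi$ *of discrete Arthur type* if $\sigma=h/2$ for an $\mathfrak{sl}_2$-triple $(e,h,e^-)$ in $\mathfrak g^{\phi_0}$, such that the resulting parameter $\psi:\mathbf W_F\times SL_2\to G$ has a finite group $A=Z_G(\psi)/Z(G)$. In that case let $\epsilon_\psi$ be Arthur's sign character. Let $\mathrm{Ev}(\pi_v)$ be the microlocal stalk at $\psi_v$ of the perverse sheaf attached to $\pi_v$. It is nonzero precisely when $\pi_v$ lies in the microlocal packet of $\psi_v$ [ABV, Vog, CFMMX]. A subscript $e$ denotes the fibre over $e\in V$.

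**Theorem B** (see Proposition 5.1 and Theorem 5.3).

*(a) If $\phi$ is not of discrete Arthur type, then $\mathcal A^2_\tau=0$.*

*(b) If it is, then*
$$\mathcal F\big(H_*(\mathcal X_e)^A\big)\cong\bigoplus_{\pi=\otimes_{v\in S}\pi_v}\pi\otimes\Big(\epsilon_\psi\otimes\bigotimes_{v\in S}\mathrm{Ev}(\pi_v)\Big)^A ,$$
*where $\pi_v$ runs over the irreducible representations with the same cuspidal support as $\mathrm{Ind}(\tau_v)$.*

*(c) In that case $\mathcal A^2_\tau$ is isomorphic to the subrepresentation of (b) that corresponds to the $\mathbb H$-submodule generated by the cycles $[\mathcal Z_{P,e}]$.*

Part (b) is the space predicted by Arthur's multiplicity formula, and part (c) identifies its residual part. In particular every multiplicity in $\mathcal A_\tau^2$ is bounded by Arthur's.

Let $\mathfrak g(1)$ be the $1$-eigenspace of $\mathrm{ad}(h)$, a representation of $\mathbf W_F$ via $\phi_0$. Let $J_v$ be the Langlands quotient of $\mathrm{Ind}(\tau_v)$ with trivial enhancement.

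**Theorem C** (see Corollary 5.4). *Let $\phi$ be of discrete Arthur type.*

*(a) If $L(\tfrac12,\mathfrak g(1))\neq0$, then $\bigotimes_{v\in S}J_v$ occurs exactly once in $\mathcal A^2_\tau$.*

*(b) If $L(s,\mathfrak g(1))$ vanishes to odd order at $s=\tfrac12$, then $\mathcal A^2_\tau=0$.*

For example, let $\pi_0$ be a cuspidal representation of $PGL_2$ with Zariski dense parameter and $L(\frac12,\pi_0)\ne0$. By the embedding $SL_2\times E_7\to E_8$, each of the six distinguished nilpotent orbits of $E_7$ then yields a residual representation of $E_8$.

Theorem B covers the whole residual spectrum of $PGL_n$, $SO_5$ and $G_2$, and 29 of the 40 classes of proper Levi subgroups of $E_8$. We do not treat number fields, or Levi subgroups with a factor of another type.

Several ideas come from elsewhere.

- Kazhdan and Okounkov [KO1, KO2] introduced the stratification of this problem by nilpotent orbits, and the geometric use of $H^1$ of the curve. Related filtrations appear in [Fra, GLR].
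- Section 2 adapts [Hei, Sol2, VV]. Lemma 4.2 is a form of Lusztig's induction theorem [Lus], see also [Sol1, Appendix B].
- The localized pullback in Section 5 is in the spirit of [KL]. Appendix A is a version of the residue of Jeffrey and Kirwan [JK].

## 1. The setup

We write $H^H_*$ for equivariant Borel–Moore homology with complex coefficients, and $\omega$ for dualizing complexes. Degree shifts are suppressed. For a representation $U$ of a torus, $\mathrm{eu}(U)$ is the product of its weights. Subgroups of $G$ that act on varieties, in particular centralizers, are taken modulo $Z(G)$. We fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$.

### 1.1. Parameters

The centre of $\mathcal M$ is a torus. Hence $\mathcal M$ is the quotient of a product of general linear groups by a central split torus, and so are its Levi subgroups. For all these groups [Laf, LRS] give the following.

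- Cuspidal automorphic representations are globally generic and have multiplicity one. They are in bijection with the classes of parameters that lie in no proper parabolic subgroup. The unitary ones have parameters that are pure of weight $0$.
- There is a similar bijection for supercuspidal representations. The local and global bijections are compatible with each other, with twists and with automorphisms.
- The centralizer of a Weil–Deligne parameter is connected. It equals the centre if the parameter lies in no proper parabolic subgroup.

Put $H=Z_G(\phi)$ and $T=Z(M)$. Then $T$ is a self-centralizing maximal torus of $H$, and $\sigma\in\mathfrak t_{\mathbb R}$. The group $W_\phi=N_H(T)/T$ is the stabilizer of $\tau$. The group $H$ has finitely many orbits on $V$. We put $R=\mathbb C[[\mathfrak t]]$, with fraction field $\mathbb K$. A hat denotes completion at $0$. Torsion refers to the ring $H_H^*(\mathrm{pt})=\mathcal O(\mathfrak t)^{W_\phi}$.

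To a parabolic subgroup of $\mathcal G$ we attach the parabolic subgroup $P\subset G$ *opposite* to the usual dual one, and we write $\mathrm{Ind}_P$ for normalized induction. Let $\mathfrak u_P$ be the nilradical and $P_H=P\cap H$. For a $T$-module $U$, let $U_P$ be the sum of the weight spaces whose weights occur in $\mathfrak u_P$.

Let $\mathrm{Par}(M)$ be the set of $P$ with Levi factor $M$. We call $P\in\mathrm{Par}(M)$ *positive* if $(\sigma,\kappa)>0$ for all nonzero $\kappa$ in the closed chamber of $P$ in $\mathfrak t_{\mathbb R}$. Here $(\ ,\ )$ is the Killing form.

### 1.2. Local varieties

For $v\in S$ let $(\lambda_v,N_v)$ be the Frobenius-semisimple Weil–Deligne parameter of $\phi$. By purity there is a unique $\mathfrak{sl}_2$-triple $(N_v,h_v,N_v^-)$ in $\mathfrak m$, centralizing a bounded parameter $\lambda_v^u$, with $\lambda_v=\lambda^u_v|\cdot|^{h_v/2-\sigma}$. By uniqueness the triple commutes with $Z_G(\phi_0)$. Put
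$$H_v=Z_G(\lambda_v)\supset H,\qquad V_v=\{y\in\mathfrak g:\mathrm{Ad}(\lambda_v(w))y=|w|y\ \text{ for all }w\}.$$

Let $(\mathcal M_v,\varsigma)$ be the cuspidal support of $\tau_v$, with $M_v\subset M$. Then $T_v=Z(M_v)$ is a maximal torus of $H_v$, and $W_v=N_{H_v}(T_v)/T_v$ is the stabilizer of $\varsigma$. Let $\mathcal B_v$ be the variety of parabolic subgroups $H_v$-conjugate to a member of $\mathrm{Par}(M_v)$. Define
$$Y_v=\{(y,Q)\in V_v\times\mathcal B_v:y\in\mathfrak u_Q\},\qquad K_v=\mathrm{pr}_{1,*}\,\omega_{Y_v},$$
$$\mathbb H_v=\mathrm{End}^*_{H_v}(K_v)=H_*^{H_v}(Y_v\times_{V_v}Y_v).$$
The orbit of $Q\in\mathrm{Par}(M_v)$ gives a piece $Y_Q$ of $Y_v$, a summand $K_Q$ and an idempotent $1_Q$.

The variety $Y_v\times_{V_v}Y_v$ is a union of vector bundles over the $H_v$-orbits in $\mathcal B_v\times\mathcal B_v$. So $\mathbb H_v$ is even and spanned by algebraic cycles.

The complex $K_v$ has the same simple summands as the complex of [Sol1] for the group $Z_G(\lambda_v^u)$ and its maximal torus. Thus $\hat{\mathbb H}_v$ is Morita equivalent to a completed graded Hecke algebra. Its simple modules correspond to the simple summands of $K_v$. These include the intersection complexes of the constant sheaves on all orbits [Sol1, Theorem B and §4].

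### 1.3. The potential

Let $C$ be the curve of $F$, and $\underline{\mathfrak g}$ the middle extension of the local system $\mathrm{Ad}\circ\phi$. Let $\Sigma_0$ be the generalized $1$-eigenspace of Frobenius on $H^1(C_{\overline{\mathbb F}_q},\underline{\mathfrak g})$. The same eigenspaces in $H^0$ and $H^2$ are $\mathfrak h$ and $V^*$. The cup product and the Lie bracket therefore give a quadratic map $\xi\mapsto[\xi\cup\xi]$ from $\Sigma_0$ to $V^*$.

Let $\Sigma_v=N_v+(V_v\cap\mathfrak g^{N_v^-})$, regarded as a vector space with origin $N_v$. Let $\tilde\Sigma_v$ be its preimage in $Y_v$. Put
$$\Sigma=\Sigma_0\times\prod_{v\in S}\Sigma_v,\qquad\tilde\Sigma=\Sigma_0\times\prod_{v\in S}\tilde\Sigma_v,$$
$$\Theta(x,\xi,(y_v))=\langle x,[\xi\cup\xi]\rangle+\sum_{v\in S}(x,y_v)\qquad(x\in V).$$
The function $\Theta$ is $H$-invariant, and we write $\Theta_x=\Theta(x,\cdot)$. The space $\Sigma$ lies in a finite dimensional $\mathfrak g^{\phi_0}$-module. Let $\Sigma^x$ be the subspace killed by $x$.

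Let $\varrho(t)$ act by $t$ on $\Sigma_0$ and by $t^2\mathrm{Ad}(t^{-h_v})$ on $\Sigma_v$. This action contracts $\Sigma$, lifts to $\tilde\Sigma$, commutes with $H$ and multiplies $\Theta$ by $t^2$.

The slice $\Sigma_v$ is transversal to the $H_v$-orbits. This holds at $N_v$, and then everywhere by means of $\varrho$. It holds likewise inside any parabolic or Levi subalgebra containing $\mathfrak m$. In particular $\tilde\Sigma$ is smooth.

**Lemma 1.1.** *(a) All eigenvalues of $\sigma$ on $\Sigma$ are negative.*

*(b) Every critical point of $\Theta_x$ on $\tilde\Sigma$ lies over $\Sigma^x$.*

*Proof.* (a) On $\Sigma_v$ we have $h_v/2-\sigma=1$ and $h_v\le0$. On $\Sigma_0$ we have $\sigma=-1/2$ by Deligne's purity theorem.

(b) For $\Sigma_0$ this is Poincaré duality. Let $(y,Q)\in\tilde\Sigma_v$ be critical. Then for some $a\in[N_v^-,\mathfrak g]$ the function $(x+a,\cdot)$ is critical at $(y,Q)$ on all of $Y_v$. Differentiating along $H_v$ gives $[x+a,y]=0$. Now $[x,y]\in\mathfrak g^{N_v^-}$, while
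$$\mathfrak g=[y,[N_v^-,\mathfrak g]]\oplus\mathfrak g^{N_v^-}.$$
This decomposition holds at $y=N_v$, and then on $\Sigma_v$ by means of $\varrho$. Hence $[x,y]=0$. ∎

Define
$$\mathcal X=\{\mathrm{Re}\,\Theta\ge0\}\subset V\times\tilde\Sigma,\qquad\mathbf M=H_*^H(\mathcal X),\qquad\mathbb H=\bigotimes_{v\in S}\mathbb H_v .$$
The algebra $\mathbb H$ acts on $\mathbf M$ through the sheaves $K_v$. This action commutes with pushforward, restriction and Gysin maps along $V$.

A superscript $L$ indicates an object built from a Levi subgroup $L\supset M$ instead of $G$. By Lemma 1.1(a), $\Sigma^M$ is a point. So $\tilde\Sigma^M$ is the product of the fibres of the varieties $Y_v^M$ over the $N_v$.

Let $P\in\mathrm{Par}(M)$. Consider the part of $\tilde\Sigma$ where $\xi\in\Sigma_{0,P}$ and $Q_v\subset P$ for all $v$. It equals $\Sigma_P\times\tilde\Sigma^M$. Put
$$\mathcal Z_P=H\times_{P_H}(V_P\times\Sigma_P\times\tilde\Sigma^M).$$
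As $\Theta$ is $T$-invariant, we get a proper map $j:\mathcal Z_P\to\{\Theta=0\}\subset\mathcal X$. We define
$$\mathbf E_P=\mathbb H\cdot j_*H_*^H(\mathcal Z_P),\qquad\mathbf E=\sum_P\mathbf E_P,\qquad\mathbf E'=\sum_{P\text{ not positive}}\mathbf E_P .$$
Let $\mathcal Z$ be the disjoint union of the $\mathcal Z_P$, for $P$ modulo $W_\phi$.

## 2. Formal completion at a cuspidal support

Fix $v\in S$. Let $P$ be a parabolic subgroup with Levi factor $L\supset M$, and write $L_v=L\cap H_v$. Consider
$$V_v^L\xleftarrow{\ p\ }V_v\cap\mathfrak p\xrightarrow{\ i\ }V_v,\qquad\mathcal R_v=p_*i^!K_v .$$
The closed subvariety $\{Q\subset P\}$ of $Y_v$ is a vector bundle over $Y_v^L$. It defines a morphism $\iota:K_v^L\to\mathcal R_v$. Its $H_v$-saturation is a union of components of $Y_v$, which defines an idempotent $1_P$.

**Lemma 2.1.** *(a) $\mathcal R_v$ is a direct sum of shifts of summands of $K_v^L$.*

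*(b) The map $\gamma\mapsto\gamma\circ\iota$ is a bijection $\mathbb H_v1_P\to\mathrm{Hom}^*_{L_v}(K_v^L,\mathcal R_v)$.*

*(c) The restriction of $\mathcal R_v$ to $\Sigma_v^L$ is the direct image of the dualizing complex of $\tilde\Sigma_v|_{\Sigma_v\cap\mathfrak p}$.*

*Proof.* (a) The preimage of $V_v\cap\mathfrak p$ in $Y_v$ is the union of the attracting cells of a cocharacter that defines $P$. These are affine bundles over copies of pieces of $Y_v^L$. So $\mathcal R_v$ is an iterated extension of even shifts of summands of $K_v^L$. It splits because $\mathbb H_v^L$ is even.

(b) The left adjoint of $p_*i^!$ sends $K_v^L$ to $1_PK_v$, and $\iota$ is the unit of the adjunction.

(c) By contraction, $p_*$ is $*$-restriction to the zero section, both on $V_v\cap\mathfrak p$ and on $\Sigma_v\cap\mathfrak p$. By transversality, $*$-restriction and $!$-restriction to the slice agree up to a shift. So restriction to the slice commutes with $i^!$ and with $p_*$. ∎

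Let $R_v=\mathbb C[[\mathfrak t_v]]$. The centre of the Bernstein block of $\varsigma$ has completion $R_v^{W_v}$ at $\varsigma$. Let $\widehat{\mathrm{Rep}}_v$ be the category of representations in this block with a compatible action of $R_v^{W_v}$. It contains $\hat I_Q=\mathrm{Ind}_Q(\varsigma\otimes R_v)$ for $Q\in\mathrm{Par}(M_v)$. Let $\mathrm{Wh}$ be the functor of Whittaker coinvariants.

**Proposition 2.2.** *There is an equivalence $\mathcal F_v$ from $\hat{\mathbb H}_v$-modules to $\widehat{\mathrm{Rep}}_v$ such that*
$$\mathcal F_v(\hat{\mathbb H}_v1_Q)=\hat I_Q,\qquad\mathrm{Wh}(\mathcal F_vN)=\hat H_*^{H_v}(Y_v)\otimes_{\hat{\mathbb H}_v}N .$$
*The same holds for $\mathcal M$, and $\mathrm{Ind}_P$ corresponds to $\hat{\mathbb H}_v1_P\otimes_{\hat{\mathbb H}_v^M}(-)$.*

*Proof.* By Bernstein's second adjointness, the $\hat I_Q$ form a family of projective generators. By Rodier's theorem, $\mathrm{Wh}(\hat I_Q)$ is free of rank one over $R_v$. We fix generators. Also $\hat H_*^{H_v}(Y_Q)=R_v$. We show that the homomorphisms between the $\hat I_Q$, and the algebra $\hat{\mathbb H}_v$, act faithfully on these copies of $R_v$ with the same image. Put
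$$c(Q',Q)=\frac{\mathrm{eu}\big(V_{v,Q'}/V_{v,Q'}\cap V_{v,Q}\big)}{\mathrm{eu}\big(\mathfrak h_{v,Q}/\mathfrak h_{v,Q}\cap\mathfrak h_{v,Q'}\big)} .$$

Over the fraction field, the homomorphisms $\hat I_Q\to\hat I_{Q'}$ have the basis $J_{Q'|wQ}\,t_w$ with $w\in W_v$. Here $t_w$ is translation by $w$, and $J$ is the standard intertwining operator.

On $\mathrm{Wh}$, the operator $J$ acts by the inverse of Shahidi's local coefficient. Up to a unit, that coefficient is the Galois $\gamma$-factor [GL]. Indeed, one globalizes $\varsigma$ with principal series constituents at all other places, and compares the two functional equations. Hence $J_{Q'|wQ}\,t_w$ acts on $\mathrm{Wh}$ by a unit times $c(Q',wQ)\,w$.

Order $W_v$ by the dimensions of the corresponding Bruhat cells of $\mathcal G$. Expand a homomorphism in the above basis, and let $w$ be maximal among the terms that occur. Its coefficient lies in $R_v$. This is seen by evaluating on functions that vanish on the closures of the other cells involved.

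The closures of the vector bundles from §1.2 form an $R_v$-basis of $\hat{\mathbb H}_v$. By localization they act as $\pm c(Q',wQ)\,w$, plus terms that are lower in the Bruhat order of $H_v$.

Both algebras contain $R_v$ and the $t_w$. For adjacent $Q,Q'$ they share one more operator. We use Harish-Chandra's rank one theory [Sil, §5.4.2], [Hei, §1], in which $\mu^{-1}$ is a unit times $c(Q,Q')c(Q',Q)$.

- If $\mathfrak h_{v,Q}=\mathfrak h_{v,Q'}$, then $\mu$ does not vanish and $J_{Q'|Q}$ is regular. This gives the operator $c(Q',Q)$. Geometrically it is restriction to $V_{v,Q}\cap V_{v,Q'}$ followed by pushforward.
- Otherwise $Q'=s_\alpha Q$ for a root $\alpha$ of $H_v$, and $V_{v,Q}=V_{v,Q'}$. Along $\alpha=0$ the operator $J_{Q'|Q}$ has a simple pole, and the rank one induced representation is irreducible. So the multiple of $t_{s_\alpha}J_{Q'|Q}$ that acts as $s_\alpha$ on $\mathrm{Wh}$ is regular, and is the identity on $\alpha=0$. This gives the operator $\alpha^{-1}(1-s_\alpha)$. Geometrically it comes from a $\mathbb P^1$-bundle.

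Compose $t_w$ with these operators along a minimal gallery from $wQ$ to $Q'$. The result has leading term $\pm c(Q',wQ)\,w$, and its other terms are lower in both orders. By triangularity, these compositions form a basis of both algebras.

The same argument works for $\mathcal M$. On either side, induction of morphisms is determined by the action on the copies of $R_v$. This gives the last claim. ∎

We write $\mathrm{IC}(\pi_v)$ for the summand of $K_v$ that corresponds to an irreducible $\pi_v$, and $\mathcal F$ for the product of the $\mathcal F_v$.

**Corollary 2.3.** *Let $P\in\mathrm{Par}(M)$. The module $\mathbf L_{v,P}=\hat H_*^T(\tilde\Sigma_v|_{\Sigma_{v,P}})$ is generated by the image of $\hat H_*^T(\tilde\Sigma_v^M)$, and*
$$\mathcal F_v(\mathbf L_{v,P})\cong\mathrm{Ind}_P(\tau_v\otimes R).$$
*Pushforward identifies its Whittaker space with $R\cdot[\Sigma_{v,P}]$.*

*Proof.* The element $N_v$ lies in the open orbit of $V_v^M$ and has a connected stabilizer. So $H_*(\tilde\Sigma_v^M)$ is the simple $\mathbb H_v^M$-module attached to the constant sheaf on $V_v^M$. That is the unique generic simple module, so it corresponds to $\tau_v$. Unramified twists correspond to the tensor factor $\mathcal O(\mathfrak t)$ of $\mathbb H_v^M$.

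By Lemma 2.1,
$$\mathbf L_{v,P}=\hat{\mathbb H}_v1_P\otimes_{\hat{\mathbb H}_v^M}\hat H_*^T(\tilde\Sigma_v^M).$$
Now apply Proposition 2.2. The map on Whittaker spaces is a surjection between free $R$-modules of rank one. ∎

Since $H_*(\tilde\Sigma^M)$ is simple and $S\ne\emptyset$, the module $\mathbf E_P$ is generated by the single class $j_*[\mathcal Z_P]$.

## 3. Eisenstein series as homology classes

For $P\in\mathrm{Par}(M)$, let $\hat I_P$ be the space of vectors in $\mathrm{Ind}_P(\tau\otimes R)$ that are spherical outside $S$. It is the tensor product over $R$ of the $\mathrm{Ind}_P(\tau_v\otimes R)$ for $v\in S$.

The global intertwining operators identify all the $\hat I_P\otimes\mathbb K$ with one space $\mathbf J$. It is an absolutely irreducible representation over $\mathbb K$. The group $W_\phi$ acts on $\mathbf J$ semilinearly, by translations followed by intertwining operators. Put
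$$\mathcal E_P=\Big\{\sum_{w\in W_\phi}wg:g\in\hat I_P\Big\},\qquad\mathcal E=\sum_P\mathcal E_P,\qquad\mathcal E'=\sum_{P\text{ not positive}}\mathcal E_P .$$

By [MW2, Chapter VI and Appendix II], the space $\mathcal A_{\tau^\vee}$ is spanned by the Taylor coefficients at $z=0$ of the functions $p(z)E(f,-z)$. Here $E(f,\cdot)$ is an Eisenstein series for $\tau^\vee$ along a fixed parabolic subgroup, and $p$ clears the poles.

**Lemma 3.1.** *The space $\mathcal A_{\tau^\vee}$ is the continuous smooth dual of $\mathcal E$. The subspace $\mathcal A^2_{\tau^\vee}$ is the annihilator of $\mathcal E'$.*

*Proof.* The $\tau^\vee$-component of the constant term of a form along $P$ is a continuous functional on $\hat I_P$. These components determine the form [MW2, I.3.7].

Let $D$ be a continuous functional on $R$. By the constant term formula and the adjointness of intertwining operators, the form $D(pE(f,\cdot))$ gives the functional
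$$g\mapsto D\Big(p\,\big\langle f,\textstyle\sum_wwg\big\rangle\Big).$$
So the functionals factor through $\mathcal E$.

At a fixed level, $\mathcal E$ is a submodule of the finitely generated $R^{W_\phi}$-module $p^{-1}\hat I_{P_0}$, where $P_0$ is the fixed parabolic subgroup. By the Artin–Rees lemma, every continuous functional on $\mathcal E$ extends to that module. Hence it has the above form.

The last claim is Langlands' criterion [MW2, I.4.11]. ∎

**Theorem 3.2.** *There is an isomorphism $\mathcal E\cong\mathcal F(\hat{\mathbf E}/\mathrm{torsion})$ that matches $\mathcal E_P$ with the image of $\hat{\mathbf E}_P$.*

*Proof.* The complement of $\mathcal X$ has no $T$-fixed points. So $\hat{\mathbf M}/\mathrm{torsion}$ embeds in $\mathbf J'=H_*^T(V\times\tilde\Sigma)\otimes\mathbb K$. The group $W_\phi$ acts semilinearly on $\mathbf J'$, commuting with $\mathbb H$.

Let $\mathbf L_P=\hat H_*^T(V_P\times\tilde\Sigma|_{\Sigma_P})\subset\mathbf J'$. By Corollary 2.3, $\mathcal F(\mathbf L_P)\cong\hat I_P$, and thus $\mathcal F(\mathbf J')\cong\mathbf J$. By localization on $H/P_H$, the image of $\hat{\mathbf E}_P$ in $\mathbf J'$ is
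$$\Big\{\sum_wwg:g\in\mathrm{eu}(\mathfrak h_P)^{-1}\mathbf L_P\Big\}.$$
It remains to choose the isomorphism $\mathcal F(\mathbf J')\cong\mathbf J$ so that it is $W_\phi$-equivariant and sends $\mathrm{eu}(\mathfrak h_P)^{-1}\mathbf L_P$ to $\hat I_P$ for all $P$. By irreducibility, both conditions can be tested on a Whittaker functional.

Pushforward to $V\times\Sigma$ gives a $W_\phi$-equivariant Whittaker functional on $\mathcal F(\mathbf J')$. It sends $\mathrm{eu}(\mathfrak h_P)^{-1}\mathbf L_P$ onto
$$\frac{\mathrm{eu}(V/V_P)\,\mathrm{eu}(\Sigma)}{\mathrm{eu}(\mathfrak h_P)\,\mathrm{eu}(\Sigma_P)}\,R.\tag{3.1}$$

By the functional equations, the Whittaker coefficient of Eisenstein series is a $W_\phi$-equivariant functional on $\mathbf J$. By the Casselman–Shalika formula it sends $\hat I_P$ onto $L^S(1,\mathfrak u_P^\vee)^{-1}R$, see [Sha, Lom]. The functional equation and Grothendieck's formula give, up to units of $R$,
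$$L(1,\mathfrak u_P^\vee)=L(0,\mathfrak u_P)=\frac{\mathrm{eu}(\Sigma_{0,P})}{\mathrm{eu}(\mathfrak h_P)\,\mathrm{eu}(V/V_P)},\qquad L_v(1,\mathfrak u_P^\vee)=\mathrm{eu}(\Sigma_{v,P})^{-1}.$$
So $\hat I_P$ is sent onto
$$\frac{\mathrm{eu}(\mathfrak h_P)\,\mathrm{eu}(V/V_P)}{\mathrm{eu}(\Sigma_P)}\,R.\tag{3.2}$$
Now (3.2) is (3.1) multiplied by $\mathrm{eu}(\mathfrak h/\mathfrak t)/\mathrm{eu}(\Sigma)$. This factor is $W_\phi$-invariant and independent of $P$. We normalize the isomorphism so that the two Whittaker functionals differ by this factor. ∎

## 4. Structure of the module $\mathbf E$

Let $x\in V$, with orbit $O=Hx$. Choose an $\mathfrak{sl}_2$-triple $(x,h,x^-)$ in $\mathfrak g^{\phi_0}$ with $h\in\mathfrak h$. Then $\nu=\sigma-h/2$ commutes with the triple. Let $T_x$ be a maximal torus of the centralizer of the triple in $H$. It has $\nu$ in its Lie algebra, and after conjugation we may assume $T_x\subset T$.

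If $T_x=1$, then $\nu=0$, the orbit $O$ is open, and $\phi$ is of discrete Arthur type. Assume from now on that $T_x\neq1$. Choose a generic cocharacter $\kappa$ of $T_x$, near the ray of $-\nu$ if $\nu\ne0$. Put
$$L=Z_G(T_x),\qquad\mathfrak p=\mathfrak g_{\kappa\ge0}.$$

Vectors killed by $x$ have $h$-weights $\geq0$. So Lemma 1.1(a) shows that $\nu<0$ on $\Sigma^x$, whence
$$\Sigma^x\subset\Sigma_P.\tag{4.1}$$
Likewise $\nu<0$ on the conormal space of $O$ at $x$. Hence $T_x$ has only nonzero weights on the normal space. Finally $(\sigma,\kappa)=(\nu,\kappa)\le0$, so no member of $\mathrm{Par}(M)$ contained in $P$ is positive.

**Lemma 4.1.** *The set $O\cap\mathfrak p$ is a single $P_H$-orbit, and it is open in $V\cap\mathfrak p$.*

*Proof.* We work inside $\mathfrak g^{\phi_0}$. On $\mathfrak h$ we have $h=-2\nu$. So $\mathrm{ad}(x):\mathfrak h\to V$ is surjective on the $T_x$-weight spaces with $\nu\le0$, and injective on those with $\nu\ge0$. In particular $P_Hx$ is open in $V\cap\mathfrak p$.

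Let $\mathfrak q=\mathfrak g_{\nu\le0}\supset\mathfrak p$. Then $\dim O=\dim\mathfrak h/(\mathfrak h\cap\mathfrak q)+\dim V\cap\mathfrak q$. Hence every $x'\in O\cap\mathfrak p$ lies in the open orbit of $V\cap\mathfrak q$, which is that of $x$.

It follows that the component $x_0'$ of $x'$ in $\mathfrak g_{\nu=0}$ has the following property. Inside $\mathfrak g^{\phi_0}_{\nu=0}$, the map $\mathrm{ad}(x'_0)^2$ is a bijection from $\sigma$-weight $-1$ to $\sigma$-weight $1$. This map is block triangular with respect to $\kappa$. So the $\mathfrak l$-component of $x'$ has the same property in $\mathfrak l^{\phi_0}$, and therefore lies in the open orbit of $V^L$.

After conjugating by $L_H$ we get $x'\in x+V_P$. The orbit of $x$ under the unipotent radical of $P_H$ is open and closed in $x+V_P$, so it contains $x'$. ∎

For an equivariant complex $\mathcal K$ on $\prod_vV_v^L$, put
$$\Psi(\mathcal K)=H^*_{T_x}\Big(\Sigma^L,\ \Gamma_{\mathrm{Re}\,\Theta_x\ge0}\big(\omega_{\Sigma_0^L}\boxtimes\mathcal K|_{\prod\Sigma_v^L}\big)\Big).$$
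Write $K^L=\boxtimes_vK_v^L$ and $\mathcal R=\boxtimes_v\mathcal R_v$.

**Lemma 4.2.** *There is an $\mathbb H$-linear isomorphism $H_*^{T_x}(\mathcal X_x)\cong\Psi(\mathcal R)$.*

*Proof.* Write $\Sigma=\Sigma^\ge\oplus\Sigma^<$ according to the weights of $\kappa$. On $\Sigma^\geq$ the function $\Theta_x$ factors through $\Sigma^L$. So by Lemma 2.1(c), $\Psi(\mathcal R)$ is the homology of the part of $\mathcal X_x$ over $\Sigma^\ge$.

Let $\mathcal D$ be the direct image of $\omega_{\mathcal X_x}$ on $\Sigma$. We must show that $\mathcal D$ has no cohomology on $\Sigma\setminus\Sigma^\ge$. It is equivariant for the actions of $\mathbb R_{>0}$ through $\kappa$ and through $\varrho$. Dividing by the first action, we may replace $\Sigma\setminus\Sigma^\ge$ by $\Sigma^\ge\times\mathbb S$, where $\mathbb S$ is a sphere in $\Sigma^<$.

For $t<1$, the map induced by $\varrho(t)$ strictly decreases the norm of a nonzero $\Sigma^\ge$-component. Indeed, the rescaling by $\kappa$ that returns to $\mathbb S$ cannot increase that norm. So the cohomology of $\mathcal D$ is the same on all tubes around the compact set $\{0\}\times\mathbb S$. It therefore equals the cohomology of the restriction of $\mathcal D$ to that set.

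There $\Theta_x=0$, so the stalks of $\mathcal D$ are computed by vanishing cycles. They are zero by Lemma 1.1(b) and (4.1). ∎

Let $D\subset\Psi(K^L)$ be the set of restrictions to $x$ of the classes in $j_*H_*^{L_H}(\mathcal Z^L)$. This makes sense because $x$ lies in the open orbit of $V^L$. Define an additive subfunctor of $\Psi$ by
$$\Psi^D(\mathcal K)=\sum_{f\in\mathrm{Hom}^*(K^L,\mathcal K)}\Psi(f)(D).$$

The torus $T_x$ is central in $L$ and acts trivially on all varieties attached to $L$. Hence the inclusion $\Psi^D(K^L)\subset\Psi(K^L)$ is the tensor product of $\mathcal O(\mathfrak t_x)$ with an inclusion of vector spaces. By Lemma 2.1(a) and (b) we obtain
$$\Psi(\mathcal R)/\Psi^D(\mathcal R)\text{ is torsion-free over }\mathcal O(\mathfrak t_x),\qquad\Psi^D(\mathcal R)=\mathbb H\cdot\Psi(\iota)(D).\tag{4.2}$$

**Theorem 4.3.** *If $\phi$ is not of discrete Arthur type, then $\mathbf E'=\mathbf E$. Otherwise $\mathbf E'$ is the kernel of the restriction map $\mathbf E\to H_*(\mathcal X_e)^A$.*

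*Proof.* Let $V'\subset V$ be closed and $H$-stable, and let $O=Hx$ be open in $V'$, with $T_x\ne1$. Suppose that $a\in\mathbf E$ comes from a class $a'$ on $\mathcal X|_{V'}$. We claim that modulo $\mathbf E'$, the class $a$ comes from $V'\setminus O$. Let $m\in H_*^{H_x}(\mathcal X_x)$ be the restriction of $a'$ to $O$.

*Step 1: the image of $m$ in $H_*^{T_x}(\mathcal X_x)$ lies in $\Psi^D(\mathcal R)$.*

Consider the Gysin map $i_x^!:\mathbf M\to H_*^{T_x}(\mathcal X_x)$. The class $i_x^!a$ is $m$ times the Euler class of the normal space of $O$, which is nonzero. By (4.2) it suffices to show that $i_x^!\mathbf E$ lies in $\Psi^D(\mathcal R)$ after tensoring with the fraction field of $\mathcal O(\mathfrak t_x)$. As $\Psi^D(\mathcal R)$ is $\mathbb H$-stable, we need only consider $j_*t$ with $t\in H_*^H(\mathcal Z)$.

By localization, $t$ is a sum of classes on the pieces of $\mathcal Z^{T_x}$. Each piece is a copy of a piece of $\mathcal Z^L$. The class on it lies in the span of $H_*^{L_H}(\mathcal Z^L)$ over the fraction field, because $t$ and the normal bundle are $L_H$-equivariant.

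Each piece maps to $\tilde\Sigma$ through $L_v$-equivariant embeddings of pieces of $Y_v^L$ in $Y_v$. These embeddings define a morphism $f:K^L\to\mathcal R$. So the contribution of the piece to $i_x^!j_*t$ is, up to scalars, in $\Psi(f)(D)$.

*Step 2: lifting $m$.*

Let $P_x$ be the stabilizer of $x$ in $P_H$. Its maximal reductive subgroup has identity component $T_x$. By Lemma 4.1, the proper map $H\times_{P_H}(V\cap\mathfrak p)\to V$ has image $\overline O$, and its fibre over $x$ is $H_x/P_x$.

Let $c\in H^*_{P_x}(\mathrm{pt})$ be the Euler class of this fibre, divided by its Euler characteristic. Then $m$ is the transfer from $P_x$ to $H_x$ of $c\cdot m$.

By Step 1 and (4.2), $c\cdot m\in\mathbb H\cdot\Psi(\iota)(D)$. The elements of $\Psi(\iota)(D)$ are restrictions to $x$ of $P_H$-equivariant classes that come from the part of $\mathcal Z$ over parabolic subgroups contained in $P$. Indeed, that part is an affine bundle over $\mathcal Z^L$. So $c\cdot m$ is the restriction of an $\mathbb H$-combination of such classes.

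Induce this combination from $P_H$ to $H$. We get a class $b'$ over $\overline O$ whose restriction to $O$ is $m$. Its image in $\mathbf M$ lies in $\mathbf E'$, since no parabolic subgroup contained in $P$ is positive. Then $a'-b'$ comes from $V'\setminus O$, which proves the claim.

*Step 3: conclusion.*

If $\phi$ is not of discrete Arthur type, the claim applies to all orbits, so $\mathbf E=\mathbf E'$. Otherwise it applies to all orbits except the open orbit $He=H/A$. Hence the kernel of restriction lies in $\mathbf E'$.

Conversely, suppose that $P\in\mathrm{Par}(M)$ is not positive, and that $\mathfrak u_P$ contains a point of $He$, say $e$. There is then a nontrivial representation of $G$ with a $P$-stable line on which $h=2\sigma$ has weight $\le0$. This line is killed by $e$, so it is fixed by $SL_2$. Thus $\psi$ lies in a proper parabolic subgroup, and hence in a proper Levi subgroup. That contradicts the finiteness of $A$. So $\mathcal Z_{P,e}$ is empty, and $\mathbf E'$ restricts to zero. ∎

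## 5. The residual spectrum

Assume that $\phi$ is of discrete Arthur type. Put $N=H_*(\mathcal X_e)$, and let $\mathbf E_e\subset N^A$ be the image of $\mathbf E$. It is generated by the classes $[\mathcal Z_{P,e}]$.

Since $\sigma=h/2$ is negative on $\Sigma$, we have $\Sigma^e=0$. So all critical points of $\Theta_e$ lie over the origin. By contraction, $N$ is the cohomology of the vanishing cycles of $\Theta_e$ on $\tilde\Sigma$.

Let $\mathrm{Ev}(\pi_v)$ be the stalk at $N_v$ of the vanishing cycles of $(e,\cdot)$ on $\mathrm{IC}(\pi_v)|_{\Sigma_v}$. These vanishing cycles form a perverse sheaf supported at one point, so the stalk sits in a single degree. It is the microlocal stalk at the conormal vector $(N_v,e)$, computed on a normal slice as in [CFMMX].

**Proposition 5.1.** *The $\mathbb H$-module $N$ is semisimple, and $A$-equivariantly*
$$\mathcal F(N)\cong\bigoplus_\pi\pi\otimes\epsilon_\psi\otimes\bigotimes_{v\in S}\mathrm{Ev}(\pi_v).$$

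*Proof.* By the Thom–Sebastiani theorem [Mas], $N$ is a tensor product with one factor for each $\Sigma_v$ and one for $\Sigma_0$.

For the factor at $v$ we decompose $K_v$ into simple summands. Morphisms of positive degree between simple perverse sheaves act as zero, because the $\mathrm{Ev}(\pi_v)$ sit in one degree. So this factor is semisimple and corresponds to $\bigoplus\pi_v\otimes\mathrm{Ev}(\pi_v)$.

On $\Sigma_0$ the function $\Theta_e$ is a nondegenerate quadratic form. Its factor is a line in degree $\dim\Sigma_0$, on which $A$ acts by $\det(\Sigma_0)$.

Decompose $\mathfrak g=\bigoplus_k\alpha_k\otimes\mu_k\otimes\beta_k$ into irreducible representations of $A\times\mathbf W_F\times SL_2$. The space $\Sigma_0$ comes from the $h$-weight $-1$. Hence
$$\det(\Sigma_0)=\prod_{\dim\beta_k\text{ even}}\det(\alpha_k)^{\mathrm{ord}_{s=1/2}L(s,\mu_k)} .$$
As $\mathfrak g$ is orthogonal, the terms cancel in dual pairs, except those where $\alpha_k\otimes\mu_k$ is symplectic. A symplectic $\alpha_k$ has trivial determinant. For a symplectic $\mu_k$ the parity of the order is given by the root number. What remains is the product of the $\det\alpha_k$ with $\mu_k$ symplectic and $\epsilon(\frac12,\mu_k)=-1$. This is Arthur's character $\epsilon_\psi$ [Art]. ∎

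Verdier self-duality of vanishing cycles gives a perfect pairing on $N$. Under it, the adjoint of an element of $\mathbb H$ is its transpose.

**Lemma 5.2.** *(a) The pairing is nondegenerate on $\mathbf E_e$.*

*(b) If $a\in\mathbf E$ is torsion, then its restriction $a_e$ is orthogonal to $\mathbf E_e$.*

*Proof.* (a) Because of $\varrho$, the monodromy on $N$ has finite order. Let $N_1$ be its invariant part, graded by perverse degree. Let $\eta\in\mathbb H$ be a relatively ample class for the projective map $\tilde\Sigma\to\Sigma$.

By [Sai, Théorème 5.3.1], the perverse direct images along this map satisfy hard Lefschetz, and their primitive parts are polarized Hodge modules. Their unipotent vanishing cycles are supported at a point and have trivial monodromy. By [Sai, §5.2] they are polarized Hodge structures, for the pairing induced by duality. So $(N_1,\eta)$ satisfies hard Lefschetz and the Hodge–Riemann relations.

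The subspace $\mathbf E_e$ is spanned by classes of algebraic cycles in $\Theta_e^{-1}(0)$. These are real Hodge classes in $N_1$. By Proposition 5.1, $\mathbf E_e$ is a graded direct summand of the $\mathbb H$-module $N_1$. So it has a Lefschetz decomposition, and its primitive parts are spanned by real Hodge classes. On these the Hodge–Riemann forms are definite.

(b) Torsion is preserved by $\mathbb H$. So it suffices to pair $a_e$ with $(j_*t)_e$ for $t\in H_*^H(\mathcal Z_P)$.

Regard $a$ as a cohomology class with coefficients in $\Gamma_{\mathrm{Re}\,\Theta\ge0}\mathbb C$. As $\Theta\circ j=0$, the pullback of this complex along $j$ is the pullback of the vanishing cycles. By Lemma 1.1(b) it is supported on the closed set $\tilde{\mathcal N}\subset\mathcal Z_P$ where the $\Sigma_P$-coordinate lies in $\Sigma^x$.

The complex maps to the constant sheaf. So $j^*a$ defines a cohomology class on $\mathcal Z_P$ with support in $\tilde{\mathcal N}$. Put $b=j^*a\cap t\in H_*^H(\tilde{\mathcal N})$.

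Localized pullback is Verdier dual to the map that assigns to a cycle in $\Theta^{-1}(0)$ its vanishing cycle class. Hence, up to sign, the pairing of $a_e$ with $(j_*t)_e$ is the degree of $b_e$.

Push $b$ forward along the projective factor $\tilde\Sigma^M$. We get a torsion class on a closed subset of
$$\mathcal Y=H\times_{P_H}(V_P\times\Sigma_P).$$
Its image in $H_*^H(\mathcal Y)\cong\mathcal O(\mathfrak t)$ is zero, because that module is torsion-free. By Lemma A.1, $b_e$ has degree zero. ∎

**Theorem 5.3.** *For arbitrary $\tau$, we have $\mathcal A^2_\tau=0$ unless $\phi$ is of discrete Arthur type. In that case $\mathcal A^2_\tau\cong\mathcal F(\mathbf E_e)$.*

*Proof.* By Lemma 5.2, torsion elements of $\mathbf E$ restrict to zero at $e$. Theorems 3.2 and 4.3 then show that $\mathcal E/\mathcal E'\cong\mathcal F(\mathbf E_e)$ in the discrete case, and that $\mathcal E/\mathcal E'=0$ otherwise. By Lemma 3.1, this quotient is the contragredient of $\mathcal A^2_{\tau^\vee}$.

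The Petersson product identifies the contragredient of $\mathcal A^2_{\tau^\vee}$ with $\mathcal A^2_{\tau'}$, where $\tau'$ has parameter $\phi_0|\cdot|^{\sigma}$. The parameter of $\tau'$ is of discrete Arthur type if and only if $\phi$ is. In that case the two are conjugate by the Weyl element of $SL_2$, so $\mathcal A^2_{\tau'}=\mathcal A^2_\tau$. As $\tau\mapsto\tau'$ is an involution, both claims follow. ∎

Let $J_v$ be the representation for which $\mathrm{IC}(J_v)$ is the intersection complex of the constant sheaf on $H_vN_v$. Note that
$$\dim\Sigma_0=\mathrm{ord}_{s=1/2}L(s,\mathfrak g(1)).$$

**Corollary 5.4.** *Let $\phi$ be of discrete Arthur type.*

*(a) If $\Sigma_0=0$, then $\bigotimes_{v\in S}J_v$ has multiplicity one in $\mathcal A^2_\tau$.*

*(b) If $\dim\Sigma_0$ is odd, then $\mathcal A^2_\tau=0$.*

*Proof.* (a) The restriction of $\mathrm{IC}(J_v)$ to $\Sigma_v$ is a skyscraper at $N_v$, with trivial action of the stabilizer. So $\mathrm{Ev}(J_v)$ is the trivial character. Also $\epsilon_\psi=1$. Hence the multiplicity is at most one.

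Choose $P$ for which $\sigma$ is dominant. Then $V_P=V$ and $\Sigma_P=0$, so $\mathcal Z_{P,e}=H/P_H\times\tilde\Sigma^M$. Cap with the Euler class of $H/P_H$. We find that $\mathbf E_e$ contains the image of
$$\sum_{g\in\pi_0(H)}g\,u\qquad\text{for every }u\in H_*(\tilde\Sigma^M).$$
Here $u$ is viewed as a class on the fibre of $\tilde\Sigma$ over the origin.

By Corollary 2.3, the classes $u$ generate the homology of this fibre, which corresponds to $\bigotimes_v\mathrm{Ind}_P(\tau_v)$. So some $u$ has a nonzero component in the summand $\boxtimes_v\mathrm{IC}(J_v)$. That component is fixed by $H$. It survives in $N$, because the summand is a skyscraper on $\Sigma$.

(b) Let $X_P$ be the fibre over $e$ of $H\times_{P_H}V_P$. It is a disjoint union of components of the $\sigma$-fixed locus in a Springer fibre of $Z_G(\phi_0)^\circ$. So it has no odd homology [DLP].

The spaces $\Sigma_{0,P}$ form an isotropic vector bundle over $X_P$. Its fundamental class lies in an even degree of
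$$H_*(X_P)\otimes H_*\big(\{\mathrm{Re}\,\Theta_e\ge0\}\cap\Sigma_0\big).$$
The second factor sits in degree $\dim\Sigma_0$, so this class is zero. The class $[\mathcal Z_{P,e}]$ in $N$ is obtained from it by a smooth pullback and a proper pushforward. Hence $\mathbf E_e=0$. ∎

## Appendix A. Degrees over the open orbit

Let $\phi$ be of discrete Arthur type, with open orbit $O=He$. Let $\mathcal Y=H\times_{P_H}(V_P\times\Sigma_P)$. Let $\mathcal N\subset\mathcal Y$ be the closed set where the $\Sigma$-coordinate is killed by the $V$-coordinate $x$. Its fibre over $e$ is the projective variety $X_P$.

**Lemma A.1.** *If $b\in H_*^H(\mathcal N)$ maps to zero in $H_*^H(\mathcal Y)$, then $b_e\in H_*(X_P)$ has degree zero.*

*Proof.* Let $\mathfrak g_i$ be the $i$-eigenspace of $\mathrm{ad}(2\sigma)$ on the semisimple Lie algebra $\mathfrak g^{\phi_0}$. The function
$$f(x)=\prod_{i>0}\det\big(\mathrm{ad}(x)^i:\mathfrak g_{-i}\to\mathfrak g_i\big)^i$$
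is nonzero exactly on $O$. It is semi-invariant of weight $\theta=\prod_{i\in\mathbb Z}\det(\mathfrak g_i)^i$. The differential of $\theta$ is the pairing with $2\sigma$ under the Killing form of $\mathfrak g^{\phi_0}$.

The variety $\mathcal Y$ is projective over an affine variety. It has only constant invariant functions, because a cocharacter of $T$ contracts $V_P\times\Sigma_P$. So its GIT quotients are projective. We linearize by $\mathcal L_0\otimes\theta^k$, with $\mathcal L_0$ ample on $H/P_H$ and $k$ large.

*Points over $O$ are semistable.* Since $A$ is finite, a power of $\mathcal L_0$ has invariant sections on $O\times H/P_H$ without common zeros. After multiplication by a power of $f$, they extend to $V\times H/P_H$.

*Points of $\mathcal N$ over $x\notin O$ are unstable.* The element $\nu$ of Section 4 is rational and nonzero. A positive multiple of $-\nu$ is a cocharacter that fixes $x$ and contracts $\Sigma^x$. Its pairing with $\theta$ is a negative multiple of $(\sigma,\nu)=(\nu,\nu)>0$, for the Killing form of $\mathfrak g^{\phi_0}$. There are finitely many orbits, and the weights of $\mathcal L_0$ at the limit points are bounded. So these cocharacters are destabilizing for large $k$.

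*Semistable points are stable for generic $\mathcal L_0$.* Otherwise some semistable point is fixed by a nontrivial torus that acts trivially on the line bundle. Up to conjugacy, maximal tori of stabilizers belong to a finite set of subtori of $T$. The line bundle is given by a character of $T$, which we can choose nontrivial on all of these.

Thus $\mathcal Y^{ss}/H$ is a projective orbifold, and $(\mathcal N\cap\mathcal Y^{ss})/H=X_P/A$ is closed in it. The restriction of $b$ to $X_P/A$ maps to zero in the homology of $\mathcal Y^{ss}/H$. Pushforward preserves degrees, so $b_e$ has degree zero. ∎
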